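# Limits on Testing Equivalence with Subcube Conditioning

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, the number of subcube conditional queries needed to test whether two unknown distributions on $\{0,1\}^n$ are equal. It is $\widetilde\Theta(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$ against total variation distance $\varepsilon$, and $\widetilde\Theta(n^{3/4}/\varepsilon^2)$ against Hellinger distance $\varepsilon$. The best published upper bound was $\widetilde O(n/\varepsilon^2)$. The lower bounds hold already for product distributions, so under this oracle arbitrary dependence between coordinates costs only logarithmic factors. The tester pins random coordinates of a sample one at a time. It uses a global change statistic to compare the two conditional laws, and uses the same statistic to find the times at which they are worth comparing.

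## 1 Introduction

Deciding whether a high-dimensional system has changed is a basic statistical task. With independent samples and no model assumptions, its cost is exponential in the dimension. One remedy is to assume a model, such as a product law or an Ising model [CDKS17, DDK19]. Another is to let the experimenter fix some of the variables and observe the rest. This is *subcube conditioning* [CRS15, BC18], and it leads to the following problem.

> $\mathbb{EQ}$: *Given subcube conditional samples from two unknown laws $\pi,\mu$ on $\{0,1\}^n$, decide whether $\pi=\mu$ or their distance is at least $\varepsilon$.*

The natural approach applies a chain rule and compares one conditional marginal at a time. It needs $\widetilde O(n/\varepsilon^2)$ queries [AFL24], and reads one bit of each $n$-bit answer. For product laws, pooling all the bits brings the cost down to $\Theta(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$ [CDKS17]. Our question is: *does unknown dependence between the coordinates make $\mathbb{EQ}$ harder than it is for product laws?*

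**Contribution.** We show that it does not, apart from polylogarithmic factors. We give a polynomial-time tester that makes $\widetilde O(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2)$ queries and assumes nothing about $\pi$ or $\mu$. This closes the gap in both $n$ and $\varepsilon$. The same method gives the optimal rate in Hellinger distance.

Gangrade, Nazer and Saligrama [GNS20] found a dichotomy for structural changes in Ising models. A change confined to a few sites costs about as much to detect as the model costs to learn. A change spread over many sites can be detected far more cheaply by one global statistic, provided its terms are nearly uncorrelated. Our tester has a similar split. Changes on a few coordinates are found by learning marginals, and all other changes by a global statistic. The converse, like theirs, proceeds by bounding the $\chi^2$-divergence of a small widget and lifting it by tensorisation.

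*Technical Novelty.* In [GNS20], decorrelation comes from a forest or high-temperature assumption. Random pinning supplies it for any law, but only at most times, and the entire difference between $\pi$ and $\mu$ may be visible for just a few steps. Our main lemma (Lemma 9) shows that such a burst leaves a lasting displacement of the marginals, with probability proportional to the strength of the burst. Bursts can therefore be located by change detection on a coarse grid of times.

### 1.1 Related Work

**Subcube Conditioning.** Conditional sampling was introduced in [CFGM13, CRS15]. The first subcube testers for identity and equivalence, polynomial in $n$, appear in [BC18]. Distance estimation is studied in [KMP23], and [AFL24] gives the $\widetilde O(n/\varepsilon^2)$ equivalence tester. Uniformity can be tested with $\widetilde O(\sqrt n/\varepsilon^2)$ queries [CCKLW21, CM24]. Other problems need nearly linearly many, including monotonicity testing [CCRSW25] and identity testing in KL divergence [BCŠV23].

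**Testing Structured Models.** The lower bound in total variation is due to [CDKS17], for product laws. It transfers to our setting because conditioning a product law reveals nothing new [BC18]. Other distances between product laws are treated in [BGKV21].

**Borrowed Tools.** That random pinning removes correlations goes back to [Mon08, RT12], and [AGR24] uses it to process many coordinates at once in parallel sampling. Our global statistic is of the inner-product type used in [CQ10, CDVV14]. Checking its variance through squared inner products follows the mean tester of [CCKLW21]. Preliminary samples are used to deal with heavy elements in [BFRSW00, DK16]. Dividing effort among dyadic scales is due to Levin [Lev85].

## 2 Problem Definitions and Notation

A *query* names one of $\pi,\mu$ and a partial assignment. It returns an independent sample from that law, conditioned on the assignment. If the assignment has probability zero, the oracle either samples from some fixed law or reports an error. Our tester rejects on an error, and never causes one when $\pi=\mu$.

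Let $d_{\rm TV}=\frac12\sum_x|\pi(x)-\mu(x)|$ and $d_{\rm H}^2=1-\sum_x\sqrt{\pi(x)\mu(x)}$. Define $Q_{\rm TV}(n,\varepsilon)$ as the least number of adaptive queries that distinguishes $\pi=\mu$ from $d_{\rm TV}\ge\varepsilon$, with error at most $1/3$ in each case. Define $Q_{\rm H}(n,\varepsilon)$ likewise.

A *symbol* is a pair $\alpha=(i,c)\in[n]\times\{0,1\}$. We write $x_\alpha=\mathbf 1\{x_i=c\}$, and $\nu(\alpha)=\mathbb E_\nu x_\alpha$ for a law $\nu$. For a function $u$ on symbols and a set $S$ of symbols, put
$$u[x]=\frac1n\sum_\alpha u(\alpha)x_\alpha,\qquad u[\nu]=\mathbb E_\nu u[x],\qquad \|\nu-\nu'\|_S^2=\frac1n\sum_{\alpha\in S}(\nu(\alpha)-\nu'(\alpha))^2 .$$
We abbreviate $u[\nu]-u[\nu']$ to $u[\nu-\nu']$. Let $\Phi_S(x)=(x_\alpha/\sqrt n)_{\alpha\in S}$, so that $\|\Phi_S(x)\|^2=\mathbf 1_S[x]\le1$. Let $\sigma_S(\nu)$ be the Frobenius norm of the covariance matrix of $\Phi_S$ under $\nu$.

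The letters $c,C$ denote absolute constants when used in bounds, and $\lesssim$ hides such a constant. For a sufficiently large constant $C_0$, set
$$\delta=(\varepsilon/2n)^{C_0},\qquad \ell=\ln(1/\delta),\qquad L=\lceil\sqrt n\rceil,\qquad T=L\lceil 2n\ell/L\rceil .$$

## 3 The Query Complexity of $\mathbb{EQ}$

**Theorem 1.** *For all $n\ge1$ and $0<\varepsilon\le1/2$,*
$$Q_{\rm TV}(n,\varepsilon)\le \ell^{C}\Big(\frac{n^{3/4}}{\varepsilon}+\frac{\sqrt n}{\varepsilon^2}\Big),\qquad Q_{\rm H}(n,\varepsilon)\le \ell^{C}\,\frac{n^{3/4}}{\varepsilon^2}.$$
*The testers run in time polynomial in $n$ and $1/\varepsilon$.*

**Theorem 2.** *For $n\ge C$ and $\varepsilon\le c$, even when both laws are products,*
$$Q_{\rm TV}(n,\varepsilon)\gtrsim \frac{n^{3/4}}{\varepsilon}+\frac{\sqrt n}{\varepsilon^2},\qquad Q_{\rm H}(n,\varepsilon)\gtrsim\frac{n^{3/4}}{\varepsilon^2}.$$

Theorem 1 is the new result. The first bound of Theorem 2 is from [CDKS17]. We include a short proof of its $n^{3/4}$ term, since the same widget gives the Hellinger bound. All proofs are in the appendices.

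**Structure of the Bounds.** The term $\sqrt n/\varepsilon^2$ is the cost of pooling $n$ weak, nearly uncorrelated signals. The term $n^{3/4}/\varepsilon$ comes from rare symbols, whose differences are hidden by the fluctuations of slightly more common ones.

### 3.1 Proof Technique

Draw a sample and reveal its coordinates at random. A martingale expansion splits the distance between $\pi$ and $\mu$ into contributions from the conditional marginals at each step. There are three obstacles to testing these marginals.

*Correlated coordinates.* The variance of the global statistic can be large at some steps, but its total over all steps is bounded (Lemma 7). So we estimate the variance at each tested step and choose the sample size accordingly. This cost needs to be bounded only when $\pi=\mu$, because a tester that exceeds its budget can reject.

*Heavy tails.* Estimating the variance is cheap only if every sample contains few of the symbols under test. We therefore choose those symbols at least $L$ steps in advance. The intervening pins then bound their number in almost every conditional sample. This misses symbols that became rare only recently. On average there are few of these, so a change on them is large at some coordinate and can be found by learning.

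*Short bursts.* If the signal is concentrated on far fewer than $\sqrt n$ steps, testing at uniformly random times is too expensive. Instead we measure how far the marginals move across each block of $L$ steps, and test more often in blocks where they move more. Lemma 9 shows that this finds the bursts.

**On Tightness.** The two theorems differ only by the factor $\ell^C$, which we have not tried to optimise.

## 4 The Tester

### 4.1 The Pinning Walk

Choose $B\in\{\pi,\mu\}$ by a fair coin, and draw $X\sim B$ with one query. Let $i_1,i_2,\dots$ be independent and uniform on $[n]$. The $t$-th *pin* is $\alpha_t=(i_t,X_{i_t})$, and $\mathcal F_t=\sigma(\alpha_1,\dots,\alpha_t)$. We write $\mathbb E_t$ and $\mathrm{Cov}_t$ for conditioning on $\mathcal F_t$.

Let $\pi_t,\mu_t$ be the two laws conditioned on the first $t$ pins. A sample from either costs one query. With $f_t=\Pr(B=\pi\mid\mathcal F_t)$, the conditional law of $X$ is
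$$\nu_t=f_t\pi_t+(1-f_t)\mu_t .$$
Each $\nu_t(\alpha)$ is a martingale, and the next pin equals $\alpha$ with probability $\nu_t(\alpha)/n$.

For a variable $Y=Y(B,X)\in[0,1]$, let $Y_t=\mathbb E_tY$. Its *gradient* is $u_t(\alpha)=\mathrm{Cov}_t(Y,X_\alpha)/\nu_t(\alpha)$, taken as zero if $\nu_t(\alpha)=0$. Since $Y_{t+1}-Y_t=u_t(\alpha_{t+1})$,
$$|u_t|\le1,\qquad \mathbb E_t\sum_{s\ge t}u_s^2[\nu_s]\le1. \tag{1}$$
We reserve $v_t$ for the gradient of $\mathbf 1\{B=\pi\}$. It satisfies
$$\nu_t(\alpha)v_t(\alpha)=f_t(1-f_t)\big(\pi_t(\alpha)-\mu_t(\alpha)\big).\tag{2}$$

### 4.2 Two Ways to Detect a Change

The first way is learning. A *survey at resolution $m\le1$* takes $\lceil C\ell/m\rceil$ samples from a law $\nu$ and records the empirical frequencies $\hat\nu(\alpha)$. By the Chernoff bound, with probability at least $1-\delta$,
$$\big|\sqrt{\hat\nu(\alpha)}-\sqrt{\nu(\alpha)}\big|\le\sqrt m\quad\text{for every }\alpha .$$
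We always survey both $\pi_t$ and $\mu_t$, so each symbol has a *smaller* and a *larger* estimate.

The second way is a global statistic.

**Lemma 3.** *There is a procedure that takes samples from two laws $\nu,\nu'$, a set $S$, a bound $K\in(0,1]$ and a precision $d\in[\delta^{1/10},1]$, and returns an estimate $\hat\theta\ge0$ of $\theta=\|\nu-\nu'\|_S^2$ with the following properties.*

*(a) It always uses $O(\ell/d^2)$ samples. The expected number is*
$$\lesssim\ \ell\Big(1+\frac{\sqrt K}{d}+\frac{\sigma_S(\nu)+\sigma_S(\nu')+\theta}{d^2}\Big).$$

*(b) If both laws give mass at most $\delta^2$ to $\{x:\mathbf 1_S[x]>K\}$, then $|\hat\theta-\theta|\le\theta/2+d^2/8$ with probability at least $1-\delta$.*

### 4.3 A Single Trial

A triple $(p,\gamma,\eta)$ of powers of two in $(0,1]$ is *admissible* if $p,\gamma\ge\delta^{1/20}$, $\gamma\le2p$ and $\eta\ge\varepsilon/16$. It represents three guesses: the frequency $p$ of the relevant symbols, the squared size $\gamma$ of a gradient on them, and the ratio $\eta$ of $v_t$ to that gradient. Set
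$$m=\max(p,1/L),\quad \Lambda=L\lceil\eta n^{1/4}\rceil,\quad d^2=p\eta^2\gamma,\quad N=\frac{\sqrt m}{d}+\frac{p}{Ld^2},\quad M=\max(p,1/N).$$
Note that $N\ge1$.

Time is divided into *epochs* $E_j=[j\Lambda+2L,(j+1)\Lambda+2L)$ for $j\ge0$, and into *blocks* $I_k=[kL,(k+1)L)$. Each block with $k\ge2$ lies in one epoch. A trial draws one walk and performs four steps.

1. **Surveys.** Survey at resolution $m$ at each time $j\Lambda\le T+3\Lambda$. For each epoch that meets $[0,T)$, define the following.
   - $A_j$ is the set of symbols whose smaller estimate at time $j\Lambda$ is at most $121m$.
   - $n\varphi_j$ is the number of symbols whose larger estimate at time $j\Lambda$ is at least $81m$ and whose smaller estimate at time $(j+3)\Lambda$ is at most $9m$.
   - $K_j=\min\{1,(2\kappa_j+32\ell)/L\}$, where $\kappa_j$ counts the times $t\in(j\Lambda,j\Lambda+L]$ with $\alpha_t\in A_j$.

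2. **Sitewise tests.** Select each $t<T$ independently with probability $\gamma$. For a selected $t$, put $\varphi=\varphi_j$ if $t\in E_j$, and $\varphi=2$ if $t<2L$. Let $m'=\eta^2\gamma/(200\varphi)$. If $m'\le1$, survey at resolution $m'$, and reject if $|\sqrt{\hat\pi_t(\alpha)}-\sqrt{\hat\mu_t(\alpha)}|>2\sqrt{m'}$ for some $\alpha$.

3. **Sampling rates.** If $\gamma<32/L$, set $\rho_t=\gamma$. Otherwise, for each block $I_k\subseteq E_j\cap[0,T)$, draw independent uniform times $a\in I_{k-1}$ and $b\in I_{k+1}$. Run Lemma 3 on the four pairs in $\{\pi_a,\mu_a\}\times\{\pi_b,\mu_b\}$, with set $A_j$, bound $K_j$ and precision $\sqrt{p/L}$. If $\hat\theta$ is the largest output, set
$$\hat D_k=2\hat\theta/p+1/L,\qquad \rho_t=\min\big\{1,\sqrt{\gamma\hat D_k}\big\}\quad(t\in I_k).$$

4. **Global tests.** Select each $t\in[2L,T)$ independently with probability $\rho_t$. For a selected $t\in E_j$, survey at resolution $M$. Let $S$ consist of the symbols of $A_j$ whose smaller estimate is at most $4M$. Run Lemma 3 on $(\pi_t,\mu_t)$ with set $S$, bound $K_j$ and precision $d$. Reject if $\hat\theta>d^2/4$.

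### 4.4 Cost and Power

**Proposition 4.** *If $\pi=\mu$, a trial rejects with probability at most $\sqrt\delta$. Its expected number of queries is at most $\ell^C(n^{3/4}/\eta+\sqrt n/\eta^2)$.*

Call a symbol *old* at time $t\in E_j$ if $\nu_{j\Lambda}(\alpha)\le100m$, and *new* otherwise. Every symbol is new at times $t<2L$.

**Definition.** *A witness for $(p,\gamma,\eta)$ is a variable $Y(B,X)\in[0,1]$ with gradient $u_t$, together with $\mathcal F_t$-measurable sets $S_t$, such that:*

- *every $\alpha\in S_t$ has $p/2<\nu_t(\alpha)\le p$ and $|v_t(\alpha)|\ge\eta|u_t(\alpha)|/2$;*
- *either all the $S_t$ consist of old symbols, or all consist of new symbols.*

*Its marked times are $\mathcal J=\{t<T:\gamma\le(u_t^2\mathbf 1_{S_t})[\nu_t]<2\gamma\}$. Its strength is $\gamma\,\mathbb E|\mathcal J|$.*

**Proposition 5.** *If an admissible triple has a witness of strength $h$, then its trial rejects with probability at least $ch-\sqrt\delta$.*

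**Lemma 6.** *If $d_{\rm TV}\ge\varepsilon$, some admissible triple has a witness of strength $\gtrsim\varepsilon/(\eta\ell^3)$. If $d_{\rm H}\ge\varepsilon$, some admissible triple with $\eta=1$ has a witness of strength $\gtrsim\varepsilon^2/\ell^2$.*

## 5 Discussion

Product laws are the hardest instances of $\mathbb{EQ}$, up to logarithmic factors. Strong dependence can confine the evidence to a short stretch of the walk, but in doing so it moves the marginals enough to give that stretch away.

We have not determined which logarithmic factors are necessary, or the optimal dependence on the alphabet size over $[q]^n$. It would also be interesting to know whether testing if a single unknown law is a product requires $n^{3/4}$ queries.

# Appendices

## A Appendix to §3

### A.1 Proof of Theorem 1

For total variation, run $\lceil\ell^4\eta/\varepsilon\rceil$ independent trials for each of the $O(\ell^3)$ admissible triples. Since $\eta\ge\varepsilon/16$, Proposition 4 bounds the expected total cost under $\pi=\mu$ by
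$$Q^*=\ell^C\big(n^{3/4}/\varepsilon+\sqrt n/\varepsilon^2\big).$$
Reject if any trial rejects, or as soon as more than $10Q^*$ queries would be needed. Otherwise accept.

If $\pi=\mu$, a union bound and Markov's inequality bound the error by $1/5$.

If $d_{\rm TV}\ge\varepsilon$, Lemma 6 and Proposition 5 give a triple whose trials each reject with probability $\gtrsim\varepsilon/(\eta\ell^3)$. With probability $1-e^{-c\ell}\ge2/3$, one of them rejects if it is run. Stopping early also rejects.

For Hellinger distance, run $\lceil\ell^3/\varepsilon^2\rceil$ trials for each admissible triple with $\eta=1$, and argue in the same way. All computations are counts and inner products on polynomially many samples. ∎

### A.2 Proof of Theorem 2

A subcube query to a fully supported product law can be simulated by overwriting coordinates of an ordinary sample. It therefore suffices to consider $N$ ordinary samples from each law. Testing whether a product law on $\{0,1\}^n$ is uniform or $\varepsilon$-far from uniform requires $\Omega(\sqrt n/\varepsilon^2)$ samples [CDKS17, DDK19]. This gives the second term in the bound on $Q_{\rm TV}$.

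For the remaining bounds, fix $p\le1/N$ and $0<z\le p/2$. Choose the means of each coordinate under $(\pi,\mu)$ independently, as follows. With probability $1/2$ they are $(1/N,1/N)$. Otherwise they are $(p,p)$ under the null, and $(p\pm z,p\mp z)$ with a fair sign under the alternative.

The $2N$ observed bits of one coordinate then follow the widget laws $P_0,Q_0$ of Appendix C. Lifting by tensorisation and applying Proposition 10,
$$1+\chi^2(Q_0^{\otimes n}\|P_0^{\otimes n})\le\exp\big(Cn(Nz)^4\big).$$
If $N\le cn^{-1/4}/z$, the two experiments are thus within $0.1$ in total variation. No tester can succeed, provided the alternative is $\varepsilon$-far with probability at least $0.95$.

With that probability, the number $k$ of coordinates with means $(p+z,p-z)$ is at least $n/8$. We check the distance on this event.

*Total variation.* We may assume $\varepsilon\ge n^{-1/4}$, since otherwise $\sqrt n/\varepsilon^2$ dominates. Take $p=1/n$, $z=C\varepsilon/n$ and $N=\lfloor c'n^{3/4}/\varepsilon\rfloor\le n$. The probabilities that these $k$ coordinates all vanish differ by
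$$(1-p+z)^k-(1-p-z)^k\ge2zk(1-2/n)^n\ge\varepsilon .$$

*Hellinger.* Take $p=C\varepsilon^2/n$, $z=p/2$ and $N=\lfloor c'n^{3/4}/\varepsilon^2\rfloor$. Each of the $k$ coordinates has Hellinger affinity at most $1-p/8$. Hence $d_{\rm H}^2\ge1-e^{-np/64}\ge\varepsilon^2$. ∎

## B Appendix to §4

### B.1 Two Facts about the Walk

For $\lambda>0$, let $R_t(\lambda)=\{\alpha:\min_{s\le t}\nu_s(\alpha)\le\lambda\}$, and put
$$q_t(\lambda)=\frac1n\sum_{\alpha\in R_t(\lambda)}\mathbb E_t\big(\nu_{t+1}(\alpha)-\nu_t(\alpha)\big)^2 .$$

**Lemma 7 (Pinning).** *We have $\mathbb E\sum_tq_t(\lambda)\le2\lambda$. Moreover, for $S\subseteq R_t(\lambda)$,*
$$\sigma_S(\nu_t)^2\le q_t(\lambda)\max_{\beta\in S}\nu_t(\beta).$$

*Proof.* After the martingale $\nu_t(\alpha)\in[0,1]$ first reaches $[0,\lambda]$, its remaining expected quadratic variation is at most its final second moment. This is at most its mean, and so at most $\lambda$. Summing over the $2n$ symbols gives the first claim.

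Pinning $\beta$ changes $\nu_t(\alpha)$ by $\mathrm{Cov}_t(X_\alpha,X_\beta)/\nu_t(\beta)$. Therefore
$$q_t(\lambda)=\frac1{n^2}\sum_{\alpha\in R_t(\lambda)}\ \sum_{\beta:\nu_t(\beta)>0}\frac{\mathrm{Cov}_t(X_\alpha,X_\beta)^2}{\nu_t(\beta)} .$$
Comparing with $\sigma_S(\nu_t)^2=n^{-2}\sum_{\alpha,\beta\in S}\mathrm{Cov}_t(X_\alpha,X_\beta)^2$ gives the second claim. ∎

**Lemma 8.** *Let $w_t$ be $\mathcal F_t$-measurable functions on symbols, for $s\le t<b$. Then*
$$\mathbb E_s\Big(\sum_t w_t[\nu_b-\nu_t]\Big)^2\le4\,\mathbb E_s\sum_tw_t^2[\nu_t].$$

*Proof.* The sum on the left is the conditional expectation, given $\mathcal F_b$, of
$$\sum_t\big(w_t[X]-w_t[\nu_t]\big)=\sum_t\big(w_t(\alpha_{t+1})-w_t[\nu_t]\big)-\sum_t\big(w_t(\alpha_{t+1})-w_t[X]\big).$$
The first sum on the right is a martingale for $\mathcal F_t$. The second is a martingale for $\sigma(X,\mathcal F_t)$. Each has second moment at most $\mathbb E_s\sum_tw_t(\alpha_{t+1})^2=\mathbb E_s\sum_tw_t^2[\nu_t]$. Apply Jensen's inequality and the triangle inequality. ∎

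### B.2 Proof of Lemma 3

Let $Z=\Phi_S(x)-\Phi_S(x')$ for independent $x\sim\nu$ and $x'\sim\nu'$. Put $\Sigma=\mathbb EZZ^\top$ and $s=\|\Sigma\|_F$. Then
$$\|\mathbb EZ\|^2=\theta,\qquad s\le\sigma_S(\nu)+\sigma_S(\nu')+\theta .$$

The procedure has two stages.

- Draw two batches $(Z_i),(Z_j')$ of size $N_0=\lceil\sqrt K/d\rceil$. Let $V$ be the average of $\langle Z_i,Z_j'\rangle^2$ over all pairs.
- Draw two fresh batches of size $N_1=\lceil C_1(\sqrt K/d+\sqrt V/d^2)\rceil$. Let $U$ be the average of $\langle Z_i,Z_j'\rangle$ over all pairs.

Repeat this $O(\ell)$ times, and return the positive part of the median of the values $U$. Since $V\le4$ and $\mathbb EV=s^2$, part (a) follows.

For (b), first suppose $\mathbf 1_S[x]\le K$ surely under both laws, so that $\|Z\|^2\le2K$. The average of a symmetric kernel $k$ over two batches of size $N'$ has variance at most
$$\frac{\mathbb Ek^2}{N'^2}+\frac2{N'}\,\mathbb E\big(\mathbb E[k\mid Z]\big)^2 .$$
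The quantity $Z^\top\Sigma Z$ is at most $2Ks$ and has mean $s^2$. Hence
$$\mathrm{Var}\,V\le\frac{4K^2s^2}{N_0^2}+\frac{4Ks^3}{N_0},\qquad \mathrm{Var}(U\mid N_1)\le\frac{s^2}{N_1^2}+\frac{2s\theta}{N_1}.$$

Now $K/N_0\le d\sqrt K$. By Chebyshev's inequality, either $s\le Cd\sqrt K$, or $V\ge s^2/4$ with probability at least $0.9$. In both cases $N_1\ge cC_1s/d^2$ with probability at least $0.9$. For large $C_1$, this gives $|U-\theta|\le\theta/4+d^2/16$ with probability at least $0.8$. The median obeys the same bound with probability at least $1-\delta/2$.

In general, apply this argument to the two laws conditioned on $\mathbf 1_S[x]\le K$. The samples can be coupled to agree except with probability $O(\delta^2\ell/d^2)\le\delta/2$, and $\theta$ changes by $O(\delta^2)$. ∎

### B.3 Faults

We check that $K_j$ is a valid bound. Condition on $X$, on $\mathcal F_{j\Lambda}$ and on $A_j$. Then $\kappa_j$ is binomial with parameters $L$ and $\mathbf 1_{A_j}[X]$. The Chernoff bound gives $\Pr(\mathbf 1_{A_j}[X]>K_j)\le\delta^4$.

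Fix $t\ge j\Lambda+L$. Given $\mathcal F_t$ and $A_j$, the value $K_j$ is determined and $X\sim\nu_t$. By Markov's inequality, except with probability $\delta$,
$$\nu_t\{x:\mathbf 1_{A_j}[x]>K_j\}\le\delta^3. \tag{3}$$
Under (3), the hypothesis of Lemma 3(b) holds for $\pi_t$ if $f_t\ge\delta$, and for $\mu_t$ if $1-f_t\ge\delta$.

A *fault* is an inaccurate survey, a failure of (3) at a time the trial may use, or a failure of the conclusion of Lemma 3(b) when its hypothesis holds. A trial has a fault with probability $O(T\delta)\le\sqrt\delta$. It makes $O(T)$ subroutine calls, each costing $O(\ell\delta^{-1/5})$, so faults add $O(1)$ to its expected cost. Below, statements about the outputs of subroutines are made on the event that there is no fault.

### B.4 Proof of Proposition 4

Here $\pi_t=\mu_t=\nu_t$ and $f_t=1/2$. Without a fault, neither Step 2 nor Step 4 rejects. It remains to bound the cost.

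**Step 1.** The surveys cost $O((T/\Lambda+1)\ell L)\lesssim\ell^2n^{3/4}/\eta$. Every symbol of $A_j$ has $\nu_{j\Lambda}(\alpha)\le144m$. Consequently $\mathbb EK_j\lesssim\ell m$.

**Step 2.** A symbol counted in $\varphi_j$ falls from at least $64m$ to at most $16m$ during $[j\Lambda,(j+3)\Lambda]$. A nonnegative martingale climbs back from $16m$ to $64m$ with probability at most $1/4$. Each symbol therefore makes $O(1)$ such descents in expectation. Treating the residues of $j$ modulo $3$ separately gives $\mathbb E\sum_j\varphi_j\lesssim1$.

A selected time costs $O(\ell\varphi/(\eta^2\gamma))$, and times are selected at rate $\gamma$. The expected total is
$$\lesssim\ \ell\Lambda/\eta^2\ \lesssim\ \ell\big(n^{3/4}/\eta+\sqrt n/\eta^2\big).$$

**Step 3.** This step makes queries only if $\gamma\ge32/L$. In that case $m=p\ge16/L$. Write $q_t=q_t(144p)$ and $\theta_k=\|\nu_b-\nu_a\|_{A_j}^2$. Since $A_j\subseteq R_{j\Lambda}(144p)$, orthogonality of martingale increments and Lemma 7 give
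$$\sum_k\mathbb E\theta_k\lesssim p .$$

Lemma 7 also gives $\sigma_{A_j}(\nu_a)^2\le q_a$, and likewise at $b$. As $a$ and $b$ are uniform in their blocks, $\sum_k\mathbb E(q_a+q_b)\lesssim p/L$. Cauchy–Schwarz over the at most $T/L$ blocks yields
$$\sum_k\mathbb E\big(\sigma_{A_j}(\nu_a)+\sigma_{A_j}(\nu_b)\big)\lesssim\sqrt{\ell p}.$$
By Lemma 3(a), the expected cost is
$$\lesssim\ \ell\Big(\frac TL\sqrt{\ell L}+\frac Lp\big(\sqrt{\ell p}+p\big)\Big)\ \le\ \ell^Cn^{3/4}.$$
Finally, $\hat D_k\le3\theta_k/p+2/L$. Hence $\sum_k\mathbb E\hat D_k\lesssim\ell$, and
$$\mathbb E\sum_t\rho_t^2\lesssim\ell\gamma L. \tag{4}$$

**Step 4.** Every symbol of $S$ has $\nu_t(\alpha)\le9M$. Put $r_t=q_t(9M)/(9M)$. By Lemma 7,
$$\sigma_S(\nu_t)\le9M\sqrt{r_t},\qquad \mathbb E\sum_tr_t\le2 .$$
We also have $M/d^2\le NL$. This is immediate if $M=p$. If $M=1/N$, it follows from $N^2\ge m/d^2\ge1/(Ld^2)$.

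A selected time, including its survey, thus has expected cost $O(\ell N\chi_t)$, where
$$\chi_t=1+\sqrt{K_j/m}+L\sqrt{r_t},\qquad \mathbb E\sum_t\chi_t^2\lesssim\ell^2n .$$
By Cauchy–Schwarz, the expected total is $\lesssim\ell^2N\sqrt n\,(\mathbb E\sum_t\rho_t^2)^{1/2}$. Recall that
$$N=\frac1\eta\sqrt{\frac m{p\gamma}}+\frac1{L\eta^2\gamma}.$$

If $\gamma<32/L$, then $\sum_t\rho_t^2\le T\gamma^2$. Also $m\gamma/p\lesssim1/L$, where we use $\gamma\le2p$ in the case $m=1/L$. Up to powers of $\ell$, the cost is
$$n\gamma N\lesssim\frac{n}{\eta\sqrt L}+\frac n{L\eta^2}.$$

If $\gamma\ge32/L$, then $m=p$ and (4) applies. Up to powers of $\ell$, the cost is
$$N\sqrt{n\gamma L}=\frac{\sqrt{nL}}\eta+\frac{\sqrt n}{\eta^2\sqrt{\gamma L}}.$$
Both expressions are $O(n^{3/4}/\eta+\sqrt n/\eta^2)$. ∎

### B.5 Proof of Proposition 5

We use two elementary facts. First, $W\le\min(W_+,C)+W^2/(4C)$ for every real $W$. Consequently,
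$$\mathbb EW\ge h'\ \text{ and }\ \mathbb EW^2\lesssim h'\quad\Longrightarrow\quad\mathbb E\min(1,W_+)\gtrsim h'. \tag{5}$$
Second, (1) gives $\gamma\,\mathbb E_t|\mathcal J\cap[t,\infty)|\le1$. So for any set $I\subseteq[s,\infty)$ of times,
$$\mathbb E_s\big(\gamma|\mathcal J\cap I|\big)^2\le2\gamma\,\mathbb E_s|\mathcal J\cap I|. \tag{6}$$
Note also that if times are selected independently, with probabilities summing to $z$, then at least one is selected with probability at least $\frac12\min(1,z)$.

**New symbols.** Let $t$ be marked, and put $\varphi^*=|S_t|/n$. Then $\varphi^*\ge\gamma$. Both $\pi_t(\alpha)$ and $\mu_t(\alpha)$ are at most $\nu_t(\alpha)/(f_t(1-f_t))$. Together with (2), this gives
$$\big(\sqrt{\pi_t(\alpha)}-\sqrt{\mu_t(\alpha)}\big)^2\ge\frac{\nu_t(\alpha)v_t(\alpha)^2}{4f_t(1-f_t)}\ge\nu_t(\alpha)v_t(\alpha)^2 .$$
Since $(v_t^2\mathbf 1_{S_t})[\nu_t]\ge\eta^2\gamma/4$, the left side is at least $\eta^2\gamma/(4\varphi^*)$ for some $\alpha\in S_t$. If $\varphi\ge\varphi^*/2$, then $m'\le1$ and this gap is at least $25m'$. In that case Step 2 rejects whenever it selects $t$.

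The condition $\varphi\ge\varphi^*/2$ always holds for $t<2L$. For $t\in E_j$, every symbol of $S_t$ has $\nu_{j\Lambda}(\alpha)>100m$. The condition therefore holds if at least half of $S_t$ has $\nu_{(j+3)\Lambda}(\alpha)\le4m$. Each symbol of $S_t$ has $\nu_t(\alpha)\le m$, so it violates this with conditional probability at most $1/4$. By Markov's inequality, at least half comply with conditional probability at least $1/2$.

Let $W$ be $\gamma$ times the number of marked times for which $t<2L$ or at least half comply. Then $\mathbb EW\ge h/2$, and $\mathbb EW^2\le2h$ by (6). By (5), Step 2 selects such a time with probability $\gtrsim h$.

**Old symbols.** Let $t\in E_j$ be marked. By (2), $|\pi_t-\mu_t|\ge4\nu_t|v_t|\ge2\eta\nu_t|u_t|$ on $S_t$. Therefore
$$\|\pi_t-\mu_t\|_{S_t}^2\ge2p\eta^2\gamma\ge d^2 .$$
Moreover $n^{-1}\sum_{\alpha\in S_t}\nu_t(\alpha)^2v_t(\alpha)^2\ge d^2/8$. So (2) forces $f_t(1-f_t)\ge d/4\ge\delta$, and Lemma 3(b) applies at time $t$.

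Since $\min(\pi_s(\alpha),\mu_s(\alpha))\le\nu_s(\alpha)$ at every time $s$, the set $S$ of Step 4 contains $S_t$. Thus $\hat\theta\ge3d^2/8$, and Step 4 rejects whenever it selects a marked time.

If $\gamma<32/L$, apply (5) and (6) to $W=\gamma|\mathcal J|$ to finish the proof.

Assume from now on that $\gamma\ge32/L$. For a block $I_k\subseteq E_j$, with probe times $a,b$, define
$$O_j=\{\alpha:\nu_{j\Lambda}(\alpha)\le100m\},\qquad D_k=\|\nu_b-\nu_a\|_{O_j}^2/p,\qquad J_k=|\mathcal J\cap I_k| .$$
The difference $\nu_b-\nu_a$ is a convex combination of the four differences measured in Step 3. Lemma 3(b) covers every pair whose weight is at least $\delta$, and the other pairs contribute $O(\delta)$ to the norm. As $O_j\subseteq A_j$, it follows that $\hat D_k\ge D_k$.

**Lemma 9 (Bursts move the marginals).** *Let $h_k=\gamma\,\mathbb E_{(k-1)L}J_k$. Averaging also over $a$ and $b$,*
$$\mathbb E_{(k-1)L}\min\big(1,J_k\sqrt{\gamma D_k}\big)\ge c\,h_k .$$

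*Proof.* Condition on $\mathcal F_{(k-1)L}$ and on $a$. Call a marked time $t\in I_k$ *near* if $\|\nu_t-\nu_a\|_{S_t}^2\le p\gamma/16$, and *far* otherwise. We attach to each marked time a variable $W_t$ such that
$$W_t\le2\sqrt{\gamma D_k},\qquad \mathbb E_tW_t\ge\gamma/4. \tag{7}$$

*Far times.* Put
$$w_t=\sqrt{\gamma/p}\ \frac{(\nu_t-\nu_a)\mathbf 1_{S_t}}{\|\nu_t-\nu_a\|_{S_t}},\qquad W_t=w_t[\nu_b-\nu_t]+\gamma/4 .$$
The martingale property gives $\mathbb E_tW_t=\gamma/4$. Since $w_t[\nu_t-\nu_a]\ge\gamma/4$, Cauchy–Schwarz gives
$$W_t\le w_t[\nu_b-\nu_a]\le\sqrt{\gamma D_k}.$$
Note also that $w_t^2[\nu_t]\le\gamma$.

*Near times.* Put
$$w_t=u_t\mathbf 1_{S_t},\qquad W_t=(Y_b-Y_t)\,w_t[\nu_b-\nu_t]-\gamma/2 .$$
Here $w_t^2[\nu_t]<2\gamma$, and so $n^{-1}\sum_\alpha w_t(\alpha)^2\le4\gamma/p$. By Cauchy–Schwarz,
$$|w_t[\nu_b-\nu_a]|\le2\sqrt{\gamma D_k},\qquad |w_t[\nu_t-\nu_a]|\le\gamma/2 .$$
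As $|Y_b-Y_t|\le1$, this gives the first part of (7).

For the second part, the law of total covariance gives
$$\gamma\le w_t^2[\nu_t]=\mathrm{Cov}_t(Y,w_t[X])=\mathbb E_t\big[(Y_b-Y_t)\,w_t[\nu_b-\nu_t]\big]+\mathbb E_t\,(w_tu_b)[\nu_b].$$
We have $\mathbb E_tw_t^2[\nu_b]=w_t^2[\nu_t]<2\gamma$. Because $b$ is uniform on $L$ later times, (1) gives $\mathbb E_tu_b^2[\nu_b]\le1/L$. The last term of the display is therefore at most $\sqrt{2\gamma/L}\le\gamma/4$. Hence $\mathbb E_tW_t\ge\gamma/4$.

*Summation.* Let $W=\sum_tW_t$, the sum being over marked times in $I_k$. Then $\mathbb EW\ge h_k/4$. Up to an error of at most $\gamma J_k$, the variable $W$ equals
$$Y_b\sum_{\rm near}w_t[\nu_b-\nu_t]-\sum_{\rm near}(Y_tw_t)[\nu_b-\nu_t]+\sum_{\rm far}w_t[\nu_b-\nu_t].$$
Apply Lemma 8 to each of the three sums, and (6) to the error. This gives $\mathbb EW^2\lesssim h_k$. Now use (5) together with $W_+\le2J_k\sqrt{\gamma D_k}$. ∎

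It remains to combine the blocks. Multiply $\min(1,J_k\sqrt{\gamma D_k})$ by an $\mathcal F_{(k-1)L}$-measurable factor in $[0,1]$, to obtain $Z_k\in[0,1]$ with $\mathbb E_{(k-1)L}Z_k=ch_k$. Then $\mathbb E\sum_kZ_k=ch$.

The variable $Z_k$ depends only on $\mathcal F_{(k+2)L}$ and on its own probe times. By (1), $\mathbb E_{(k+2)L}\sum_{k'\ge k+3}Z_{k'}\le1$. Hence
$$\mathbb E\Big(\sum_kZ_k\Big)^2\le7\,\mathbb E\sum_kZ_k .$$
By (5), $\mathbb E\min(1,\sum_kZ_k)\gtrsim h$. Finally, $\hat D_k\ge D_k$ gives $\sum_{t\in\mathcal J}\rho_t\ge\sum_kZ_k$. So Step 4 selects a marked time with probability at least $ch$, up to the probability $\sqrt\delta$ of a fault. ∎

### B.6 Proof of Lemma 6

Except with probability $\delta$, every coordinate is pinned by time $T$. On that event $f_T=\pi(X)/(\pi(X)+\mu(X))$.

*Total variation.* Let $G=\mathbf 1\{\pi(X)>\mu(X)\}$, with gradient $g_t$. Orthogonality of martingale increments gives
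$$\mathbb E\sum_{t<T}(v_tg_t)[\nu_t]=\mathbb E\big[(f_T-\tfrac12)G\big]\ge d_{\rm TV}/4-\delta .$$
By (1), the terms with $|v_t(\alpha)|\le\varepsilon|g_t(\alpha)|/16$ contribute at most $\varepsilon/16$. Sort the other terms as follows.

- If $|v_t(\alpha)|>|g_t(\alpha)|/2$, take $\eta=1$ and $Y=\mathbf 1\{B=\pi\}$.
- Otherwise take $Y=G$, and the power of two $\eta\le1/2$ with $\eta/2<|v_t(\alpha)/g_t(\alpha)|\le\eta$.

In both cases $\eta\ge\varepsilon/16$, and the gradient $u_t$ of $Y$ satisfies $|v_t|\ge\eta|u_t|/2$ and $|v_tg_t|\le2\eta u_t^2$ at $\alpha$.

Sort the terms further by the dyadic scale $p$ of $\nu_t(\alpha)$, and by whether $\alpha$ is old or new for $(p,\eta)$. This defines the sets $S_t$. Finally, sort the times by the dyadic scale $\gamma$ of $(u_t^2\mathbf 1_{S_t})[\nu_t]$. Necessarily $\gamma\le\min(1,2p)$.

Classes with $p$ or $\gamma$ below $\delta^{1/20}$ contribute $O(T\ell^2\delta^{1/20})\le\varepsilon/16$ in total. Each of the $O(\ell^3)$ other classes is a witness, and contributes at most $4\eta$ times its strength. One of them therefore has strength $\gtrsim\varepsilon/(\eta\ell^3)$.

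*Hellinger.* Here
$$\mathbb E\sum_{t<T}v_t^2[\nu_t]=\mathbb E\big(f_T-\tfrac12\big)^2\ge\frac18\sum_x\frac{(\pi(x)-\mu(x))^2}{\pi(x)+\mu(x)}-\delta\ge\frac{d_{\rm H}^2}4-\delta .$$
Sort as before, with $\eta=1$ and $Y=\mathbf 1\{B=\pi\}$ throughout. The scales below $\delta^{1/20}$ contribute at most $\varepsilon^2/16$, and there are $O(\ell^2)$ other classes. ∎

## C The Widget

Fix $N\ge2$, $p\le1/N$ and $0<z\le p/2$. On $2N$ bits, define
$$R=\mathrm{Ber}(1/N)^{\otimes2N},\qquad R_z=\mathrm{Ber}(p+z)^{\otimes N}\otimes\mathrm{Ber}(p-z)^{\otimes N}.$$
The widget is the pair
$$P_0=\tfrac12R+\tfrac12R_0,\qquad Q_0=\tfrac12R+\tfrac14(R_z+R_{-z}).$$
The component $R$ masks the change, as in [CDKS17].

**Proposition 10.** $\chi^2(Q_0\|P_0)\lesssim(Nz)^4$.

*Proof.* By independence,
$$\Gamma(y,y'):=\sum_\omega\frac{R_y(\omega)R_{y'}(\omega)}{R(\omega)}=\prod_{\pm}\left(1+\frac{(p\pm y-1/N)(p\pm y'-1/N)}{(1/N)(1-1/N)}\right)^{N}.$$
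This polynomial has modulus at most $e^{16}$ for complex $|y|,|y'|\le1/N$. By Cauchy's estimates, its coefficient $\Gamma_{jk}$ of $y^jy'^k$ has modulus at most $e^{16}N^{j+k}$.

Averaging over the two signs of $z$ and subtracting $R_0$ leaves only the positive even powers of each variable. Since $P_0\ge R/2$ and $Nz\le1/2$,
$$\chi^2(Q_0\|P_0)\le\frac12\sum_\omega\frac{\big(\tfrac12(R_z+R_{-z})-R_0\big)(\omega)^2}{R(\omega)}=\frac12\sum_{j,k\in\{2,4,\dots\}}\Gamma_{jk}\,z^{j+k}\lesssim(Nz)^4 .\qquad∎$$
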